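\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\T}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\bA}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title{Reflection coupling and gradient regularity\\ for the kinetic $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Interior H\"older continuity of the velocity gradient is proved for bounded weak solutions of the kinetic $p$-Laplace equation with a bounded source, in every dimension and for every $1<p<\infty$. Both the degenerate and the singular ranges are covered. The argument adapts a twisted reflection coupling from the analysis of kinetic samplers, which uses the diffusion only where the velocity gradient is large and relies on free transport elsewhere. A Liouville theorem and, for $p\geq2$, a log-Lipschitz estimate in position are obtained as consequences.
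\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is concerned with the regularity of solutions $u=u(t,x,v)$, where $(t,x,v)\in\R\times\R^d\times\R^d$, to the kinetic $p$-Laplace equation
\begin{equation}\label{eq}
\partial_tu+v\cdot\na_xu=\dv_v\big(|\na_vu|^{p-2}\na_vu\big)+f,\qquad 1<p<\infty .
\end{equation}
For $p=2$ this is Kolmogorov's equation, the model hypoelliptic equation of kinetic theory. For solutions that do not depend on $x$, it is the parabolic $p$-Laplace equation, whose bounded solutions have a H\"older continuous gradient by the theory of DiBenedetto and Friedman~\cite{DF,DiB}. In~\eqref{eq} the two difficulties are superposed. There is no diffusion in position, so any regularity in $x$ has to be inherited from the velocity variable. At the same time the diffusion in velocity vanishes ($p>2$) or blows up ($p<2$) wherever $\na_vu=0$. To our knowledge, for $p\neq2$ it was not known whether bounded weak solutions are even continuous.

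We prove the kinetic counterpart of the DiBenedetto--Friedman theorem (Theorem~\ref{main}): for every $p\in(1,\infty)$, bounded weak solutions are locally H\"older continuous, and so is $\na_vu$. The main step is an a priori estimate (Theorem~\ref{apriori}) which gives, in position, a H\"older exponent strictly above the value $1/3$ dictated by kinetic scaling. We also obtain a log-Lipschitz estimate in position for $p\geq2$ (Corollary~\ref{loglip}) and a Liouville theorem (Corollary~\ref{liouville}).

The idea comes from the coupling of Chak and Monmarch\'e~\cite{CM} for generalized Hamiltonian Monte Carlo, which goes back in continuous time to Eberle, Guillin and Zimmer~\cite{EGZ}. In these works, two states are compared through a concave function of a weighted sum of $|x-x'|$ and $|q|$, where $q=x-x'+\tau(v-v')$ and $1/\tau$ is a friction parameter. If $q$ is a fair proportion of this distance, the noise is reflected along $q$ and concavity yields a gain. If $q$ is negligible, inertia brings the positions together and the noise plays no role. Our observation is that this dichotomy matches the degeneracy of~\eqref{eq}. When a pair of points saturates a modulus of continuity built on the twisted distance, $\na_vu$ at both points is essentially the $q$-gradient of the modulus. It is therefore large in the first regime, where the equation is uniformly elliptic in $v$. It can be small only in the second regime, where ellipticity is not needed.

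Three lines of work are relevant for comparison.
\begin{itemize}
\item When the diffusion in velocity is uniformly elliptic, the theory is well developed. H\"older and Harnack estimates for rough coefficients in divergence form are proved in~\cite{WZ,GIMV}. Nonlinear fluxes with linear growth are treated in~\cite{GN}, and gradient estimates for them in~\cite{KLN}. In nondivergence form, Harnack and Aleksandrov estimates for measurable coefficients were recently obtained in~\cite{HZ,LMMNSZ}. None of these results applies to~\eqref{eq} with $p\neq2$, since $|\na_vu|^{p-2}$ is not bounded from both sides. The closest work that we know of for $p$-growth is that of Dietert and Niebel~\cite{DN}, which establishes local boundedness. Our result starts from bounded solutions.
\item We use the coupling in its analytic form, the doubling of variables of Ishii and Lions~\cite{IL}. The link between the two is explained in~\cite{PP}, and the method is applied to quasilinear parabolic equations in~\cite{AC,IJS}. Forcillo and Porretta~\cite{FP} double the variables in a twisted metric to obtain long-time contraction for linear kinetic equations. An interior estimate for~\eqref{eq} raises a further difficulty. A cutoff in $v$ makes the gradients at the two points differ, and in the second regime this mismatch falls on the singularity of the coefficients. We handle it by placing the cutoff on a third, auxiliary velocity and by letting $\tau$ depend on the scale. The test function is also flattened near $q=0$, as is customary for singular equations~\cite{OS}.
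\item The passage from H\"older estimates to the gradient is a perturbation argument in the tradition of Campanato and Caffarelli~\cite{Caf}. Because the exponent in position exceeds $1/3$, the dependence on $x$ is negligible at small scales, and $u$ can be compared with solutions of the parabolic equation. The classical facts used for this are collected in Proposition~\ref{classical}.
\end{itemize}

The results are stated in Section~\ref{sec:results}. The coupling is carried out at a single scale in Section~\ref{sec:coupling}, and the scales are combined in Section~\ref{sec:scales} to prove Theorem~\ref{apriori}. Section~\ref{sec:weak} contains the proof of Theorem~\ref{main} and Section~\ref{sec:conseq} those of the corollaries. Two regularization arguments are deferred to Appendix~\ref{app}.

\paragraph*{Notation.}
The open Euclidean ball of $\R^d$ with centre $x$ and radius $R$ is $B_R(x)$. We write $B_R=B_R(0)$, $Q_R=(-R,R)\times B_R\times B_R$ and $z=(t,x,v)$. Moreover,
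\[
\T=\partial_t+v\cdot\na_x,\qquad A(\xi)=|\xi|^{p-2}\xi,\qquad p'=\frac p{p-1},
\]
and $p_-=\min(p,2)$, $p_+=\max(p,2)$. For a matrix $S$, $|S|$ is the operator norm and $S[\zeta]=\zeta\cdot S\zeta$. The positive part of $w$ is $w_+$. The parabolic boundary of $[t_1,t_2]\times\overline B_r$ is the subset where $t=t_1$ or $|v|=r$. The constants $C,c>0$ may change from line to line.

\section{Main results}\label{sec:results}

\paragraph*{Weak solutions and interior regularity.}
Let $f$ be bounded and measurable. A \emph{bounded weak solution} of~\eqref{eq} in an open set is a function $u\in L^\infty$ with $\na_vu\in L^p_{\rm loc}$ that satisfies~\eqref{eq} in the sense of distributions. No continuity is assumed. Up to the corresponding change in $f$, the equation is preserved when $u$ is replaced by
\begin{equation}\label{sym}
-u,\qquad u(t_0+t,\,x_0+x+tv_0,\,v_0+v)\qquad\text{or}\qquad u(\lambda^pt,\lambda^{p+1}x,\lambda v).
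\end{equation}
Hence the estimates below extend by covering to compact subsets of any open set. Let
\[
\theta_p=\frac1{4-p_-}\in\Big(\frac13,\frac12\Big].
\]

\begin{theorem}[Interior gradient regularity]\label{main}
Let $d\geq1$, $1<p<\infty$ and $0<\theta<\theta_p$. Any bounded weak solution $u$ of~\eqref{eq} in $Q_8$ has a representative that is continuous in $Q_2$ and differentiable in $v$. For all $z,z'\in Q_2$ it satisfies
\begin{align}
|u(z)-u(z')|&\leq C\big(|t-t'|^\theta+|x-x'|^\theta+|v-v'|\big),\label{main1}\\
|\na_vu(z)-\na_vu(z')|&\leq C|z-z'|^\beta.\label{main2}
\end{align}
Here $\beta\in(0,1)$ depends only on $d,p$, and $C$ depends only on $d,p,\theta$ and an upper bound on $\|u\|_\infty+\|f\|_\infty$.
\end{theorem}

Some comments on the scope of the theorem are in order.
\begin{itemize}
\item In general $\na_vu$ is no better than H\"older continuous. The function $|v|^{p'}+d(p')^{p-1}t$ solves~\eqref{eq} with $f=0$, and for $p>2$ its gradient has H\"older exponent exactly $1/(p-1)$.
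\item Boundedness cannot be dropped for all $p$, since it may fail for the parabolic equation when $p<2d/(d+2)$, see~\cite{DiB}.
\item We do not claim that $\theta_p$ is optimal, and Corollary~\ref{loglip} improves on it when $p\geq2$ and $f=0$. Fluxes with measurable dependence on $z$ and the Harnack inequality are not addressed.
\end{itemize}

\paragraph*{The a priori estimate.}
The coupling is applied to smooth solutions of
\begin{equation}\label{reg}
\T u=\dv_v\big(a(|\na_vu|)\na_vu\big)+\kappa\Delta_xu+f,\qquad 0\leq\kappa\leq1,
\end{equation}
under the following condition, in which $\Lambda\geq1$ is a constant.

\begin{assumption}\label{A1}
The function $\xi\mapsto a(|\xi|)$ is smooth and positive on $\R^d$, and $\Lambda^{-1}\leq a(1)\leq\Lambda$. The function $b(s)=sa'(s)/a(s)$ satisfies
\[
p_--2\leq b(s)\leq p_+-2,\qquad |sb'(s)|\leq\Lambda\qquad\forall s>0.
\]
\end{assumption}

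\begin{theorem}[Supercritical H\"older bound]\label{apriori}
Let Assumption~\ref{A1} hold, and let $\alpha\in(0,1)$ and $\theta\in(0,\theta_p)$. Let $u$ be a smooth solution of~\eqref{reg} in a neighbourhood of $\overline Q_5$, with $\osc u\leq1$ and $|f|\leq1$. Then, for all $(t,x,v),(t,x',v')\in Q_4$,
\begin{equation}\label{holder}
|u(t,x,v)-u(t,x',v')|\leq K\big(|v-v'|^\alpha+|x-x'|^\theta\big),
\end{equation}
where $K$ depends only on $d,p,\Lambda,\alpha,\theta$.
\end{theorem}

The two theorems are proved in the following steps.
\begin{itemize}
\item Proposition~\ref{onescale} fixes a velocity scale $r$ and a time scale $\tau$. It bounds the increments of $u$ linearly in the twisted distance, up to an error coming from much smaller distances. It requires $\tau$ to be long enough for reflection to dominate transport, and short enough for transport to dominate the errors caused by the cutoff.
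\item For gradients of order one, these requirements allow $\tau=r^{2-\nu}$ with any $0<\nu<p_--1$. The associated position scale is $r\tau=r^{3-\nu}$, which explains the value of $\theta_p$. An induction on scales then gives Theorem~\ref{apriori}.
\item The bound~\eqref{holder} passes to weak solutions by approximation. On a kinetic cylinder of radius $r$, it shows that $u$ is within roughly $r^{3\theta}\ll r$ of a solution of the parabolic equation. This yields Theorem~\ref{main}.
\end{itemize}

\paragraph*{Consequences.}
Without a source, and in the degenerate range, the regularity in position improves to almost Lipschitz.

\begin{corollary}\label{loglip}
In the setting of Theorem~\ref{main}, assume $p\geq2$ and $f=0$. There is $C$, depending only on $d,p$ and an upper bound on $\|u\|_\infty$, such that in $Q_1$
\[
|u(t,x,v)-u(t,x',v)|\leq C|x-x'|\log\frac4{|x-x'|}.
\]
\end{corollary}

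\begin{corollary}\label{liouville}
For every $1<p<\infty$, bounded weak solutions of~\eqref{eq} in $\R^{1+2d}$ with $f=0$ are constant.
\end{corollary}

\section{Reflection coupling at a single scale}\label{sec:coupling}

In this section and the next, $a$ and $u$ are as in Theorem~\ref{apriori}. The diffusion in velocity in~\eqref{reg} equals $\tr(\bA(\na_vu)\na_v^2u)$, where
\[
\bA(\xi)=a(|\xi|)\Big(I+b(|\xi|)\frac{\xi\xi^{\top}}{|\xi|^2}\Big),\qquad \bA(0)=a(0)I .
\]
This matrix is positive definite because $1+b\geq p_--1>0$. We first record how its square root behaves below a given size $G$ of the gradient.

\begin{lemma}\label{sigma}
Let $G>0$, $\vartheta\in[1,2]$ and $\sigma(e)=(\bA(\vartheta Ge)/a(G))^{1/2}$. There is $C=C(d,p,\Lambda)$ such that
\begin{equation}\label{sigmab}
|\sigma(e)|^2\leq C|e|^{p_--2},\qquad|\na\sigma(e)|^2\leq C|e|^{p_--4}\qquad\text{for }0<|e|\leq1.
\end{equation}
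If $|e|=1$, then $\sigma(e)e=\varsigma e$ for some $\varsigma\geq1/C$.
\end{lemma}

\begin{proof}
Integrating the bounds on $b$ shows that, for every $s>0$, the ratio $a(sG)/a(G)$ lies between $s^{p_--2}$ and $s^{p_+-2}$. Thus $\tilde a(e):=a(\vartheta G|e|)/a(G)$ is at most $C|e|^{p_--2}$ for $0<|e|\leq1$, and at least $1/2$ for $|e|=1$. With $b$ evaluated at $\vartheta G|e|$,
\[
\sigma(e)=\sqrt{\tilde a(e)}\Big(I+(\sqrt{1+b}-1)\frac{ee^\top}{|e|^2}\Big).
\]
By Assumption~\ref{A1}, the derivatives in $e$ of $\log\tilde a$, of $\sqrt{1+b}$ and of $ee^\top/|e|^2$ are bounded by $C/|e|$. The claims follow.
\end{proof}

\subsection{Twisted distance}

Fix $\eps\in(0,1/10)$ and an integer $n\geq2$ such that
\[
\nu_n:=p_--1-1/n>0.
\]
Let $j(s)=1-(1-\min(s,1)^n)^2$ and define, for $y\in\R^d$,
\[
H(y)=\eps\int_0^{|y|/\eps}j(s)\,ds .
\]
The function $j$ is $C^1$ and equals $1$ on $[1,\infty)$. On $[0,1]$ it satisfies $s^n\leq j\leq2s^n$ and $0\leq j'\leq2ns^{n-1}$. The eigenvalues of $\na^2H(y)$ are $j'(s)/\eps$ and $j(s)/(\eps s)$, where $s=|y|/\eps$. Therefore $H\in C^2(\R^d)$, and
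\begin{gather}
|y|-\eps\leq H(y)\leq|y|,\qquad|\na H|\leq1,\qquad 0\leq\na^2H\leq\frac{2n}\eps|\na H|^{1-1/n}I,\label{H1}\\
|\na H(y)|=1\quad\text{and}\quad\na^2H(y)\na H(y)=0\qquad\text{if }|y|\geq\eps.\label{H2}
\end{gather}

Let $r,\tau>0$. To two states $(x,v)$, $(x',v')$ and an auxiliary velocity $\bar v\in\R^d$ we associate
\begin{equation}\label{ZW}
Z=\frac{x-x'}{r\tau},\qquad W=\frac{v-v'}r,\qquad y_1=\frac{v-\bar v}r-Z,\qquad y_2=\frac{v'-\bar v}r,
\end{equation}
and the twisted distance
\[
\cN=4\sqrt{|Z|^2+\eps^2}+H(y_1)+H(y_2).
\]
The difference $y_1-y_2=W-Z$ is the twisted coordinate $q$ of the introduction, up to normalization. The relative sign is reversed because~\eqref{eq} is written forward in time. From~\eqref{H1} and $4\sqrt{|Z|^2+\eps^2}\geq|Z|+3\eps$, we get
\begin{equation}\label{Nlow}
\max(|Z|,|W|)\leq\cN .
\end{equation}
As in~\cite{CM}, the distance is composed with an exponential concave function, here
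\[
f_0(s)=2(1-e^{-s}),\qquad f_0(s)\leq2s,\qquad f_0''=-f_0'=f_0-2.
\]

\subsection{Contraction}

\begin{prop}\label{onescale}
There is $c_0\in(0,1)$, depending only on $d,p,\Lambda,\eps,n$, with the following property. Let $M,r,\tau>0$, $\lambda\in(0,1]$ and $m\geq0$. Assume that $D:=\tau a(M/r)/r^2$ satisfies
\begin{equation}\label{cond}
D\geq c_0^{-1},\qquad D\,(r/\lambda)^{\nu_n}\leq c_0,\qquad\tau\leq c_0\min(\lambda^2,M).
\end{equation}
Let $\mathcal B=[t_0-\lambda,t_0]\times\overline B_{2\lambda}(x_0)\times\overline B_{4\lambda}(v_0)$ be contained in $\overline Q_5$. Assume that, for all $(t,x,v),(t,x',v')\in\mathcal B$,
\begin{equation}\label{hyp}
|u(t,x,v)-u(t,x',v')|\leq
\begin{cases}M&\text{if }\max(|Z|,|W|)\leq1,\\ mM&\text{if }\max(|Z|,|W|)\leq10\eps.\end{cases}
\end{equation}
Then, for $(x',v')=(x_0,v_0)$ and all $(x,v)$ with $\max(|Z|,|W|)\leq1$,
\begin{equation}\label{concl}
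|u(t_0,x,v)-u(t_0,x_0,v_0)|\leq M\big(10|Z|+2|W|+8\eps+m\big).
\end{equation}
\end{prop}

\begin{proof}
The constants $C,c$ depend only on $d,p,\Lambda,\eps,n$. Since $\nu_n<1$, the first two conditions in~\eqref{cond} give $\mu:=2r/\lambda\leq2c_0^2$, and we assume $\mu\leq1/2$. As $-u$ also solves an equation of the form~\eqref{reg}, it suffices to bound $u(t_0,x,v)-u(t_0,x_0,v_0)$ from above. Define
\begin{gather*}
\chi=\frac{t_0-t}\lambda+\frac{|x'-x_0|^2+|\bar v-v_0|^2}{\lambda^2},\\
\Psi=\frac{u(t,x,v)-u(t,x',v')}M-f_0(\cN)-\chi-m
\end{gather*}
on the compact set $\mathcal K$ of all $(t,x,v,x',v',\bar v)$ with $t\leq t_0$, $\chi\leq1$ and $\cN\leq1$. On $\mathcal K$ we have $|x-x'|\leq r\tau\leq\lambda$, $|v-v'|\leq r$ and $|v'-\bar v|\leq2r$, by~\eqref{H1} and~\eqref{Nlow}. So $z_1=(t,x,v)$ and $z_2=(t,x',v')$ belong to $\mathcal B$, and $u(z_1)-u(z_2)\leq M$.

We claim that $\Psi\leq0$ on $\mathcal K$. This implies~\eqref{concl}. Indeed, for $t=t_0$, $x'=x_0$ and $v'=\bar v=v_0$, we have $\chi=0$ and $\cN\leq5|Z|+|W|+4\eps$. If $\cN\leq1$, then~\eqref{concl} follows from the claim, and otherwise it follows from~\eqref{hyp}.

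Suppose that $\Psi$ has a positive maximum on $\mathcal K$. From now on, all quantities are evaluated at a maximum point. There $f_0(\cN)+\chi<1$, so that $\cN<\log2$, $\chi<1$ and $\vartheta:=f_0'(\cN)\in(1,2]$. Thus the point is interior to $\mathcal K$, except possibly for the constraint $t\leq t_0$. Also $u(z_1)-u(z_2)>mM$, so~\eqref{hyp} gives
\begin{equation}\label{far}
\max(|Z|,|W|)>10\eps .
\end{equation}

\emph{Optimality conditions.} Let $G=M/r$, $e_1=\na H(y_1)$ and $e_2=-\na H(y_2)$. The derivatives of $\Psi$ in $v$, $v'$ and $\bar v$ vanish. This gives
\begin{equation}\label{first}
\na_vu(z_i)=\vartheta Ge_i\quad(i=1,2),\qquad|e_1-e_2|=\frac{2r|\bar v-v_0|}{\vartheta\lambda^2}\leq\mu.
\end{equation}
Next, $(\partial_t+v\cdot\na_x+v'\cdot\na_{x'})\Psi\geq0$. This vector field maps $Z$ to $W/\tau$, $y_1$ to $-W/\tau$ and $y_2$ to $0$. Since $|v'|\leq5$, we obtain
\[
\frac{\T u(z_1)-\T u(z_2)}M\geq\frac\vartheta\tau\,\mathcal I-\frac{11}\lambda,\qquad\mathcal I:=\Big(\frac{4Z}{\sqrt{|Z|^2+\eps^2}}-e_1\Big)\cdot W.
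\]
Translating $x$ and $x'$ together leaves $\cN$ unchanged, so $\Delta_xu(z_1)-\Delta_xu(z_2)\leq2dM/\lambda^2$. Set $X_i=r^2\na_v^2u(z_i)/M$ and $\sigma_i=\sigma(e_i)$, with $\sigma$ as in Lemma~\ref{sigma}. Equation~\eqref{reg} and the last condition in~\eqref{cond} now yield
\begin{equation}\label{balance}
\vartheta\,\mathcal I\leq D\,\mathcal E+Cc_0,\qquad\mathcal E:=\tr(\sigma_1X_1\sigma_1)-\tr(\sigma_2X_2\sigma_2).
\end{equation}
Finally, the Hessian of $\Psi$ in $(v,v',\bar v)$ is nonpositive. In the direction $r(\zeta_1,\zeta_2,\zeta_0)$, this reads
\begin{align}
X_1[\zeta_1]-X_2[\zeta_2]&\leq\vartheta\,\na^2H(y_1)[\zeta_1-\zeta_0]+\vartheta\,\na^2H(y_2)[\zeta_2-\zeta_0]\nonumber\\
&\quad-\vartheta\big(e_1\cdot(\zeta_1-\zeta_0)-e_2\cdot(\zeta_2-\zeta_0)\big)^2+\tfrac12\mu^2|\zeta_0|^2.\label{second}
\end{align}
Choosing the vectors in~\eqref{second} amounts to choosing a coupling of the two noises. We distinguish two cases.

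\emph{Case 1: $\max(|y_1|,|y_2|)\geq\eps$.} Here the noise is reflected. Assume $|y_1|\geq\eps$. The other possibility is treated in the same way, with the indices $1$ and $2$ exchanged in the choices below. By~\eqref{H2}, $|e_1|=1$. By~\eqref{first} and Lemma~\ref{sigma}, $|\sigma_2|\leq C$, $|\sigma_1-\sigma_2|\leq C\mu$ and $\sigma_1e_1=\varsigma e_1$ with $\varsigma\geq c$. Let $k_1,\dots,k_d$ be an orthonormal basis with $k_1=e_1$.

For $i\geq2$, take $\zeta_1=\sigma_1k_i$ and $\zeta_2=\zeta_0=\sigma_2k_i$. The right-hand side of~\eqref{second} is then at most $C\mu^2$. For $i=1$, take $\zeta_1=\sigma_1k_1$ and $\zeta_2=\zeta_0=-\sigma_2k_1$, so that
\[
\zeta_1-\zeta_0=2\varsigma e_1+(\sigma_2-\sigma_1)e_1.
\]
As $\na^2H(y_1)e_1=0$, the right-hand side of~\eqref{second} is at most $C\mu^2-(2\varsigma-C\mu)_+^2$. Summing over $i$ gives $\mathcal E\leq-c$ if $c_0$ is small. On the other hand $\vartheta\,\mathcal I\geq-10|W|\geq-10$. Hence~\eqref{balance} implies $-10\leq-c/c_0+Cc_0$, which is false for small $c_0$.

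\emph{Case 2: $|y_1|,|y_2|<\eps$.} Here the gain comes from transport. We have $|W-Z|<2\eps$, so $|Z|>8\eps$ by~\eqref{far}, and $|W-Z|\leq|Z|/4$. Using $\sqrt{|Z|^2+\eps^2}\leq\frac98|Z|$, we get
\begin{equation}\label{gain}
\mathcal I\geq4\cdot\tfrac89\cdot\tfrac34|Z|-\tfrac54|Z|\geq|Z|\geq8\eps .
\end{equation}
It remains to check that the diffusion does little harm, namely that
\begin{equation}\label{harm}
\mathcal E\leq C\mu^{\nu_n}.
\end{equation}

Suppose first that $|e_1|\leq2\mu$, so that $|e_2|\leq3\mu$. Taking $\zeta_0=0$ and one of $\zeta_1,\zeta_2$ equal to zero in~\eqref{second} gives $X_1\leq2\na^2H(y_1)$ and $-X_2\leq2\na^2H(y_2)$. By~\eqref{H1} and~\eqref{sigmab},
\[
\mathcal E\leq2\sum_{i=1}^2\tr\big(\sigma_i\na^2H(y_i)\sigma_i\big)\leq C\sum_{i=1}^2|e_i|^{\nu_n}\leq C\mu^{\nu_n}.
\]
This includes the case $e_i=0$, in which $\na^2H(y_i)=0$.

Suppose next that $|e_1|>2\mu$. The segment from $e_1$ to $e_2$ lies in $\{|e_1|/2\leq|e|\leq1\}$, so~\eqref{sigmab} gives
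\[
|\sigma_1-\sigma_2|^2\leq C|e_1|^{p_--4}\mu^2,\qquad|\sigma_2|^2\leq C|e_1|^{p_--2}.
\]
We make the synchronous choice $\zeta_1=\sigma_1k_i$, $\zeta_2=\zeta_0=\sigma_2k_i$ for all the vectors $k_i$ of an orthonormal basis. Then
\[
\mathcal E\leq C|e_1|^{p_--3-1/n}\mu^2+C|e_1|^{p_--2}\mu^2\leq C\mu^{\nu_n}+C\mu^{p_-}\leq C\mu^{\nu_n},
\]
because both powers of $|e_1|$ are nonpositive. This proves~\eqref{harm}.

Combining~\eqref{balance}, \eqref{gain}, \eqref{harm} and~\eqref{cond}, we find $8\eps\leq Cc_0$, which is again false for small $c_0$. The claim follows.
\end{proof}

\section{Combining the scales}\label{sec:scales}

Proposition~\ref{onescale} needs information on distances smaller than those it controls, because the gain~\eqref{gain} vanishes with the distance. For this reason, we start from a very poor modulus of continuity, available by smoothness, and improve it at all distances at once.

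Fix $\alpha\in(0,1)$ and $\nu\in(0,p_--1)$. Choose $n\geq2$ with $\nu_n>\nu$, and set $\varkappa=(\nu_n-\nu)/3$. In this section, constants depend only on $d,p,\Lambda,\alpha,\nu$. For $\rho,s>0$, let
\[
\ell(\rho,s)=\frac{(\rho s)^{3-\nu}}{a(s^{\alpha-1}/\rho)} .
\]
With $b$ evaluated at $s^{\alpha-1}/\rho$, Assumption~\ref{A1} gives
\begin{equation}\label{logder}
\frac{\partial\log\ell}{\partial\log\rho}=3-\nu+b\in[2,p_++1],\qquad
\frac{\partial\log\ell}{\partial\log s}=3-\nu+(1-\alpha)b\in[2,p_++1].
\end{equation}
We say that $\mathrm P(\rho,R)$ holds if, for all $s>0$ and all $(t,x,v),(t,x',v')\in\overline Q_R$,
\[
|v-v'|\leq\rho s\ \text{ and }\ |x-x'|\leq\ell(\rho,s)\quad\Longrightarrow\quad|u(t,x,v)-u(t,x',v')|\leq s^\alpha .
\]
Since $\osc u\leq1$, only the values $s\leq1$ need to be checked.

\begin{lemma}\label{step}
There is $\rho_0\in(0,1)$ such that, for all $\rho\leq\rho_0$ and $R\in[4,5]$, $\mathrm P(\rho,R)$ implies $\mathrm P(2\rho,R-4\rho^\varkappa)$.
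\end{lemma}

\begin{proof}
Choose $\delta\leq2^{-p_+-1}$ such that $14\delta\leq\delta^\alpha/2$. Then choose $\eps\in(0,1/10)$ such that
\[
8\eps+m\leq\delta^\alpha/2,\qquad\text{where }m:=(10\eps)^{\alpha/(p_++1)}.
\]
Let $c_0$ be given by Proposition~\ref{onescale}. Take $s\in(0,1]$, $(t_0,x_0,v_0)\in\overline Q_{R-4\rho^\varkappa}$, and $(x,v)$ with $|v-v_0|\leq2\rho s$ and $|x-x_0|\leq\ell(2\rho,s)$. We apply Proposition~\ref{onescale} with
\[
S=s/\delta,\qquad M=S^\alpha,\qquad r=\rho S,\qquad\tau=\ell(\rho,S)/r,\qquad\lambda=\rho^\varkappa .
\]
The box $\mathcal B$ is contained in $\overline Q_R$. The first line of~\eqref{hyp} is $\mathrm P(\rho,R)$ at the value $S$. The second line is $\mathrm P(\rho,R)$ at the value $S'=(10\eps)^{1/(p_++1)}S$, because $\rho S'\geq10\eps r$ and, by~\eqref{logder}, $\ell(\rho,S')\geq10\eps r\tau$.

Let us check~\eqref{cond}. Assume $\rho\leq\delta$. Then $r\leq\rho/\delta\leq1$, $M\leq1/\delta$, and $G=M/r=S^{\alpha-1}/\rho\geq\delta/\rho\geq1$. By the definition of $\ell$, we have $D=r^{-\nu}$, and so
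\[
D\geq(\delta/\rho)^\nu,\qquad D(r/\lambda)^{\nu_n}\leq(\rho/\delta)^{3\varkappa}\rho^{-\varkappa}.
\]
The function $s\mapsto sa(s)$ is increasing, so $Ga(G)\geq1/\Lambda$. Since $1-\nu>3\varkappa$,
\[
\frac\tau M=\frac{r^{1-\nu}}{Ga(G)}\leq\Lambda(\rho/\delta)^{3\varkappa},\qquad\frac\tau{\lambda^2}\leq\frac\Lambda\delta(\rho/\delta)^{3\varkappa}\rho^{-2\varkappa}.
\]
Thus~\eqref{cond} holds when $\rho$ is small, uniformly in $s\in(0,1]$.

For the pair under consideration, $|W|\leq2\delta$ and, by~\eqref{logder}, $|Z|\leq2^{p_++1}\delta^2\leq\delta$. Hence~\eqref{concl} gives
\[
|u(t_0,x,v)-u(t_0,x_0,v_0)|\leq S^\alpha(14\delta+8\eps+m)\leq(S\delta)^\alpha=s^\alpha.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{apriori}]
Let $\rho_i=2^{-i}\rho_0$ and $R_i=5-4\sum_{l>i}\rho_l^\varkappa$. We decrease $\rho_0$ so that $R_0\geq4$. By~\eqref{logder}, $\ell(\rho,s)\leq\Lambda\rho^2s^2$ for $\rho,s\leq1$. As $u$ is Lipschitz on $\overline Q_5$, the property $\mathrm P(\rho_i,R_i)$ therefore holds for some large $i$, which may depend on $u$. Applying Lemma~\ref{step} $i$ times gives $\mathrm P(\rho_0,4)$, where $\rho_0$ does not depend on $u$.

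By~\eqref{logder}, $\ell(\rho_0,s)\geq cs^{k_0}$ for $s\leq1$, where $k_0=3-\nu+(1-\alpha)(p_+-2)$. Hence~\eqref{holder} holds with the exponents $\alpha$ and $\alpha/k_0$. The latter tends to $\theta_p$ as $\alpha\to1$ and $\nu\to p_--1$. Since exponents can be lowered on a bounded domain, the theorem follows.
\end{proof}

\section{Regularity of weak solutions}\label{sec:weak}

From now on, $u$ is a bounded weak solution of~\eqref{eq} in $Q_8$. Constants may depend on $d$, $p$, the H\"older exponents in use and an upper bound on $\|u\|_\infty+\|f\|_\infty$. The next two statements are proved in Appendix~\ref{app}.

\begin{prop}\label{transfer}
The function $u$ has a continuous representative in $Q_4$. For all $\alpha\in(0,1)$ and $\theta\in(0,\theta_p)$, it satisfies~\eqref{holder} with some constant $K$.
\end{prop}

\begin{lemma}\label{chain}
Let $w$ be continuous on an open subset of $\R^{1+2d}$, with $\na_vw\in L^p_{\rm loc}$. Assume $\T w=\dv_vF+g$ with $F\in L^{p'}_{\rm loc}$ and $g\in L^\infty_{\rm loc}$. Then, in the sense of distributions,
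\[
\T(w_+^3)=\dv_v(3w_+^2F)-6w_+F\cdot\na_vw+3gw_+^2 .
\]
\end{lemma}

A function $h(t,v)$ is called \emph{$p$-caloric} if it is continuous, $\na_vh\in L^p_{\rm loc}$, and $\partial_th=\dv_vA(\na_vh)$ in the sense of distributions. We use two classical facts.

\begin{prop}\label{classical}
Let $1<p<\infty$.
\begin{enumerate}
\item Any continuous function on the parabolic boundary of $[t_1,t_2]\times\overline B_r$ has a continuous extension to this set which is $p$-caloric in the interior. The extension lies between the minimum and the maximum of the data.
\item There is $\alpha_0=\alpha_0(d,p)\in(0,1)$ such that, if $h$ is $p$-caloric in $(-c,c)\times B_1$ and $|h|\leq L$, then $\|h(0,\cdot)\|_{C^{1,\alpha_0}(B_{1/2})}\leq C(d,p,c,L)$.
\end{enumerate}
\end{prop}

For the first item, see~\cite{KL,BBGP}. For the second, see~\cite[Chapters VIII and IX]{DiB}, or~\cite{IJS} together with~\cite{JLM}. The exponent does not depend on $c$ or $L$, since the general case reduces to $c=L=1$ by scaling and covering.

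\subsection{Freezing the position}

It is enough to consider $\theta\in(1/3,\theta_p)$. Set $\gamma=(3\theta-1)/4\in(0,1/8)$. Choose $\alpha<1$ so close to $1$ that, with $k=2+(1-\alpha)(p-2)$,
\begin{equation}\label{alpha}
(1+k)\theta\geq1+2\gamma,\qquad k\geq1+2\gamma,\qquad\alpha\geq k\theta,\qquad1-\alpha\leq\gamma\alpha_0/2.
\end{equation}
This is possible because all four inequalities are strict at $\alpha=1$. Let $K$ be given by Proposition~\ref{transfer}, enlarged so that $K\geq1+4\|u\|_\infty+\|f\|_\infty$. For $z_0=(t_0,x_0,v_0)\in Q_3$, consider the restriction of $u$ to the characteristic through $z_0$,
\[
\tilde u(t,v)=u(t_0+t,\,x_0+tv_0,\,v_0+v),\qquad|t|,|v|\leq1/10 .
\]
It satisfies a comparison principle for the parabolic equation, up to an error that is superlinear in the radius.

\begin{lemma}\label{freeze}
Let $r\leq1/10$, and let $J=[t_1,t_2]\subset[-1/10,1/10]$ have length at most $r^k$. Let $h\geq-\|u\|_\infty$ be continuous on $J\times\overline B_r$ and $p$-caloric in the interior. If $\tilde u\leq h$ on the parabolic boundary, then
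\[
\tilde u\leq h+4Kr^{1+2\gamma}\qquad\text{on }J\times\overline B_r .
\]
The same holds with $-\tilde u$ in place of $\tilde u$.
\end{lemma}

\begin{proof}
The function $U(t,x,v)=u(t_0+t,x_0+x+tv_0,v_0+v)$ is defined and continuous on $J\times\overline B_{1/2}\times\overline B_r$. It solves~\eqref{eq} with a source $\tilde f$ such that $|\tilde f|\leq K$. Let $l=r^{1+k}$ and
\[
\psi(t,x)=Kl^\theta+Kl^{\theta-1}\sqrt{|x|^2+l^2}+K(rl^{\theta-1}+1)(t-t_1).
\]
Then $\T\psi\geq K$ for $|v|\leq r$, and $\psi\geq K|x|^\theta$.

Set $w=U-h-\psi$. Where $t=t_1$ or $|v|=r$, the bound~\eqref{holder} gives $w\leq\tilde u-h\leq0$. Where $|x|=1/2$, we have $\psi\geq K/2\geq2\|u\|_\infty$, so again $w\leq0$. Moreover, $\T w=\dv_vF+g$ with
\[
F=A(\na_vU)-A(\na_vh),\qquad g=\tilde f-\T\psi\leq0.
\]
Since $A$ is monotone and $\psi$ does not depend on $v$, we have $F\cdot\na_vw\geq0$.

For $\eta>0$, the function $(w-\eta)_+$ vanishes near the three parts of the boundary just considered. By Lemma~\ref{chain}, $\int(w-\eta)_+^3\,dx\,dv$ is nonincreasing in $t$, hence zero. Thus $w\leq0$. At $x=0$ this gives
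\[
\tilde u-h\leq3Kl^\theta+Kr^k\leq4Kr^{1+2\gamma},
\]
by~\eqref{alpha}. The statement for $-\tilde u$ follows from the first symmetry in~\eqref{sym}.
\end{proof}

The oscillation in time is now controlled by a standard barrier argument.

\begin{lemma}\label{time}
There are $c_1,r_1\in(0,1/10]$ such that, if $r\leq r_1$ and $J\subset[-1/10,1/10]$ is a closed interval of length at most $c_1r^k$, then
\[
\osc_{J\times\overline B_r}\tilde u\leq10Kr^\alpha .
\]
\end{lemma}

\begin{proof}
Let $t_1=\min J$ and $L=4Kr^\alpha$. By~\eqref{holder}, it suffices to show that $|\tilde u(t,0)-\tilde u(t_1,0)|<L$ on $J$. Otherwise, let $t_2$ be the first time at which equality holds. By symmetry, we may assume $\tilde u(t_2,0)=\tilde u(t_1,0)+L$. The function
\[
h(t,v)=\tilde u(t_1,0)+Kr^\alpha+L(|v|/r)^{p'}+d(p'L)^{p-1}r^{-p}(t-t_1)
\]
is $p$-caloric. By~\eqref{holder} and the definition of $t_2$, it dominates $\tilde u$ on the parabolic boundary of $[t_1,t_2]\times\overline B_r$. Note that $\alpha(p-1)-p+k=\alpha$. Lemma~\ref{freeze} at the point $(t_2,0)$ therefore gives
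\[
4Kr^\alpha\leq Kr^\alpha+d(4Kp')^{p-1}c_1r^\alpha+4Kr^{1+2\gamma}.
\]
This is false if $c_1$ and $r_1$ are small.
\end{proof}

\subsection{The velocity gradient}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{time} and~\eqref{alpha} give $|\tilde u(t,0)-\tilde u(0,0)|\leq C|t|^{\alpha/k}\leq C|t|^\theta$ for small $|t|$. Together with~\eqref{holder}, this shows that
\begin{equation}\label{joint}
|u(t,x,v)-u(t',x',v)|\leq C\big(|t-t'|^\theta+|x-x'|^\theta\big)\qquad\text{in }Q_3.
\end{equation}

Fix $z_0\in Q_3$ and $r\leq r_1$, and let $J=[-c_1r^k/2,c_1r^k/2]$. Let $h$ be the $p$-caloric extension of the values of $\tilde u$ on the parabolic boundary of $J\times\overline B_r$. Then $|h|\leq\|u\|_\infty$, and $\osc h\leq10Kr^\alpha$ by Lemma~\ref{time}. Lemma~\ref{freeze}, applied to $(\tilde u,h)$ and to $(-\tilde u,-h)$, gives
\begin{equation}\label{close}
|\tilde u-h|\leq4Kr^{1+2\gamma}.
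\end{equation}
Since $k=p+\alpha(2-p)$, the function $r^{-\alpha}(h(r^kt,rv)-h(0,0))$ is $p$-caloric in $(-c_1/2,c_1/2)\times B_1$. It is bounded by $10K$. By Proposition~\ref{classical}, the first-order Taylor polynomial $P$ of $h(0,\cdot)$ at the origin satisfies
\[
|h(0,v)-P(v)|\leq Cr^\alpha(|v|/r)^{1+\alpha_0}\qquad\text{for }|v|<r/2.
\]
Let $\varrho=r^{1+\gamma}$, with $r$ so small that $\varrho<r/2$. Using~\eqref{close} and the last condition in~\eqref{alpha}, we obtain
\[
\sup_{|v|\leq\varrho}|u(t_0,x_0,v_0+v)-P(v)|\leq Cr^{1+2\gamma}+Cr^{\alpha+\gamma(1+\alpha_0)}\leq C\varrho^{1+\beta_1},
\]
where $\beta_1=\gamma\alpha_0/(2+2\gamma)$. This holds for every $z_0\in Q_3$ and every small $\varrho$. By Campanato's characterization of H\"older spaces, $u(t,x,\cdot)$ is bounded in $C^{1,\beta_1}(B_{5/2})$, uniformly in $|t|<3$ and $|x|<3$. Together with~\eqref{joint}, this proves~\eqref{main1}.

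Finally, let $z,z'\in Q_2$ have the same velocity. Comparing each partial derivative in $v$ with a difference quotient of step $\varrho\leq1/2$, we get from~\eqref{joint} that
\[
|\na_vu(z)-\na_vu(z')|\leq C\varrho^{\beta_1}+C|z-z'|^\theta/\varrho .
\]
Optimizing in $\varrho$ gives~\eqref{main2} with $\beta=\theta\beta_1/(1+\beta_1)$. For this last assertion we take $\theta$ to be the midpoint of $(1/3,\theta_p)$, so that $\beta$ depends only on $d$ and $p$.
\end{proof}

\section{Consequences}\label{sec:conseq}

Corollary~\ref{loglip} uses the synchronous half of the coupling over a time interval of positive length. A difference in position is traded for an earlier difference in velocity, which Theorem~\ref{main} controls. The influence of the boundary is bounded by an energy estimate of Davies--Gaffney type.

\begin{proof}[Proof of Corollary~\ref{loglip}]
Take $\theta=1/3$ in Theorem~\ref{main}, and let $L$ bound $|\na_vu|$ on $Q_2$. Fix $z_0\in Q_1$ and $y\in\R^d\setminus\{0\}$; it suffices to consider small $|y|$. Let $T\leq1/4$ be chosen later, and set $\omega=y/T$ and $t_1=t_0-T$. We will have $|\omega|\leq1/4$. For $t\in[t_1,t_0]$ and $(x,v)$ within distance $1/2$ of $(x_0,v_0)$, define
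\[
U(t,x,v)=u(t,\,x+(t-t_1)\omega,\,v+\omega),\qquad w=U-u-L|\omega|.
\]
Then $w\leq0$ at time $t_1$. By~\eqref{sym}, $\T w=\dv_vF$ with $F=A(\na_vU)-A(\na_vu)$. As $p\geq2$, we can write $F=S\na_vw$ with $S$ symmetric and $0\leq S\leq(p-1)L^{p-2}I$. Hence $|F|^2\leq CF\cdot\na_vw$. For a cutoff function $\eta(x,v)$, Lemma~\ref{chain} and Young's inequality give
\begin{equation}\label{energy}
\frac d{dt}\int\eta^2w_+^3\leq C\int\big(|\eta||\na_x\eta|+|\na_v\eta|^2\big)w_+^3 .
\end{equation}

Let $N\geq1$ be an integer. For $0\leq i\leq N$, let $Y_i(t)$ be the integral of $w_+^3(t,\cdot)$ over the ball of $\R^{2d}$ with centre $(x_0,v_0)$ and radius $1/2-i/(4N)$. By~\eqref{energy}, there is $C_1\geq1$ such that $Y_i(t)\leq C_1N^2\int_{t_1}^tY_{i-1}$. Since $Y_0\leq C$, the choice $T=1/(e^2C_1N)$ gives
\[
Y_N(t_0)\leq C\frac{(C_1N^2T)^N}{N!}\leq C(eC_1NT)^N=Ce^{-N}.
\]
The function $w_+(t_0,\cdot)$ is bounded and $\frac13$-H\"older continuous, with controlled constants. Therefore $w_+(z_0)^{3+6d}\leq CY_N(t_0)$. With $N=\lceil(3+6d)\log(1/|y|)\rceil$, we get $w(z_0)\leq C|y|$. Also $|\omega|\leq C|y|\log(1/|y|)$, which is at most $1/4$ for small $|y|$. We conclude that
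\[
u(t_0,x_0+y,v_0)-u(z_0)\leq2L|\omega|+C|y|\leq C|y|\log(1/|y|).
\]
The same argument applies to $-u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{liouville}]
Apply~\eqref{main1} to $u(\lambda^pt,\lambda^{p+1}x,\lambda v)$. The constant does not depend on $\lambda$, and letting $\lambda\to\infty$ shows that $u$ is constant.
\end{proof}

\appendix
\section{Proofs for the regularization steps}\label{app}

Let $(\phi_\delta)_{\delta>0}$ be a standard family of nonnegative mollifiers on $\R^{1+2d}$. For a locally integrable $w$, set
\[
w_\delta(t,x,v)=\int w\big(t-s,\,x-y-(t-s)\omega,\,v-\omega\big)\,\phi_\delta(s,y,\omega)\,ds\,dy\,d\omega .
\]
The changes of variables under the integral preserve Lebesgue measure and commute with $\T$ and $\na_v$. Hence $w_\delta$ is smooth, $(\T w)_\delta=\T w_\delta$ and $(\na_vw)_\delta=\na_vw_\delta$. As $\delta\to0$, $w_\delta$ tends to $w$ in $L^q_{\rm loc}$ if $w\in L^q_{\rm loc}$ with $q<\infty$, and locally uniformly if $w$ is continuous.

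\begin{proof}[Proof of Lemma~\ref{chain}]
The function $s\mapsto s_+^3$ is $C^2$, so the identity holds classically for $(w_\delta,F_\delta,g_\delta)$. Each term passes to the limit. Indeed, locally, $w_\delta\to w$ uniformly, $\na_vw_\delta\to\na_vw$ in $L^p$, $F_\delta\to F$ in $L^{p'}$ and $g_\delta\to g$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{transfer}]
For $\kappa\in(0,1)$, let
\[
a_\kappa(s)=\Big(\frac{\kappa^2+s^2}{1+\kappa^2s^2}\Big)^{(p-2)/2},\qquad A_\kappa(\xi)=a_\kappa(|\xi|)\xi .
\]
Then $a_\kappa(1)=1$, and $a_\kappa$ lies between $\kappa^{p-2}$ and $\kappa^{2-p}$. The function
\[
b_\kappa(s)=\frac{sa_\kappa'(s)}{a_\kappa(s)}=(p-2)\Big(\frac{s^2}{\kappa^2+s^2}-\frac{\kappa^2s^2}{1+\kappa^2s^2}\Big)
\]
lies between $0$ and $p-2$, and $|sb_\kappa'|\leq|p-2|$.

Let $\Omega$ be the ball of radius $15/2$ centred at the origin of $\R^{2d}$, and let $\mathcal O=(-7,7)\times\Omega$. Then $\overline Q_5\subset\mathcal O$ and $\overline{\mathcal O}\subset Q_8$. With $F=A(\na_vu)$ and $\delta$ small, $\T u_\delta=\dv_vF_\delta+f_\delta$ near $\overline{\mathcal O}$. Let $w=w^{\delta,\kappa}$ solve
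\[
\T w=\dv_vA_\kappa(\na_vw)+\kappa\Delta_xw+f_\delta\quad\text{in }\mathcal O,
\]
with $w=u_\delta$ at $t=-7$ and on $\partial\Omega$. This equation is uniformly parabolic in $(x,v)$, with a smooth, Lipschitz and strongly monotone flux. By classical theory~\cite{Lions,LSU}, it has a weak solution with
\[
w-u_\delta\in L^2(-7,7;H^1_0(\Omega))\cap C([-7,7];L^2(\Omega)),
\]
which is smooth in $\mathcal O$ and satisfies $|w|\leq\|u\|_\infty+14\|f\|_\infty$.

Let $K_0=1+2\|u\|_\infty+28\|f\|_\infty$. The function $w/K_0$ satisfies the hypotheses of Theorem~\ref{apriori} with $a=a_\kappa(K_0\,\cdot)$ and a constant $\Lambda$ depending only on $p$ and $K_0$. Thus $w$ satisfies~\eqref{holder} uniformly in $\delta$ and $\kappa$.

We now show that $w$ approximates $u$, using Fenchel's inequality in the manner of Brezis and Ekeland~\cite{BE}. The field $A_\kappa$ is the gradient of the convex function $\Phi_\kappa(\xi)=\int_0^{|\xi|}sa_\kappa(s)\,ds$. If $\Phi_\kappa^*$ is its convex conjugate, then for all $\xi,\xi',\zeta\in\R^d$,
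\[
(\zeta-A_\kappa(\xi))\cdot(\xi-\xi')\leq\zeta\cdot(\xi-\xi')-\Phi_\kappa(\xi)+\Phi_\kappa(\xi')\leq\Phi_\kappa^*(\zeta)+\Phi_\kappa(\xi')-\zeta\cdot\xi',
\]
and the last expression is nonnegative. We test the difference of the equations for $w$ and $u_\delta$ against $w-u_\delta$. The term $v\cdot\na_x$ does not contribute, and we obtain
\begin{multline*}
\frac12\sup_t\|(w-u_\delta)(t)\|_{L^2(\Omega)}^2\\
\leq\int_{\mathcal O}\Big(\Phi_\kappa^*(F_\delta)+\Phi_\kappa(\na_vu_\delta)-F_\delta\cdot\na_vu_\delta+\frac\kappa4|\na_xu_\delta|^2\Big).
\end{multline*}
As $\kappa\to0$, the increasing functions $sa_\kappa(s)$ converge locally uniformly to $s^{p-1}$, and their inverses converge locally uniformly to $s^{p'-1}$. For fixed $\delta$, the right-hand side therefore tends to
\[
\int_{\mathcal O}\Big(\frac{|F_\delta|^{p'}}{p'}+\frac{|\na_vu_\delta|^p}p-F_\delta\cdot\na_vu_\delta\Big).
\]
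This in turn tends to $0$ as $\delta\to0$, because $F=A(\na_vu)$ is the case of equality in Young's inequality. Along a diagonal sequence, $w^{\delta,\kappa}\to u$ in $L^2(\mathcal O)$ and almost everywhere.

It follows that, for almost every $t$, $u(t,\cdot)$ agrees almost everywhere on $B_4\times B_4$ with a function satisfying~\eqref{holder}. By~\eqref{eq}, the mollifications of $u$ in the variables $(x,v)$ alone have continuous representatives in $(t,x,v)$. By~\eqref{holder}, they converge to $u$ in $L^\infty_{\rm loc}(Q_4)$. Hence $u$ has a continuous representative, and~\eqref{holder} holds for every $t$.
\end{proof}

\end{document}
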